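# Strongly Exponential Lower Bounds for Monotone Polynomial Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotone polynomial programs, introduced by Pudlák and Sgall, are the model of monotone computation that corresponds to the polynomial calculus. They simulate both monotone circuits and monotone span programs, and it has been an open problem to prove a superpolynomial lower bound for them. We solve this problem. We exhibit a monotone function of $N$ variables, computable in polynomial time, that requires programs of size $2^{\Omega(N)}$ over every field. We also obtain exponential lower bounds for dag-like communication protocols whose nodes are low-rank matrices, and for polynomial calculus with lines measured by rank.

## 1 Introduction

A *monotone polynomial program* over a field $\mathbb F$ consists of a finite-dimensional space $E\subseteq\mathbb F[\xi_1,\dots,\xi_\nu]$ containing $1$, together with subspaces $A_0,A_1,\dots,A_N$ of $E$. Call a subspace $\mathcal I\subseteq E$ *closed* if $\xi_jp\in\mathcal I$ whenever $p\in\mathcal I$ and $\xi_jp\in E$. For an input $w\in\{0,1\}^N$, let $\mathcal I(w)$ be the smallest closed subspace that contains $A_0$ and every $A_e$ with $w_e=1$. The program *accepts* $w$ if $1\in\mathcal I(w)$. Its *size* is $\max\{\dim E,\nu\}$.

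When $E$ consists of all polynomials of degree at most $D$, we say that the program has *degree* $D$. It then accepts exactly when the selected polynomials have a polynomial calculus refutation of degree $D$ [8]. This is the model that Pudlák and Sgall [20] introduced to study interpolation for algebraic proofs; see [3] for the general correspondence between proof systems and monotone models. The problem of proving lower bounds for it goes back to [20]. We know of no superpolynomial bound for an explicit function, over any field, even in degree $2$.

Two special cases are well studied. Programs of degree $1$ correspond to monotone span programs [14]. For these, Pitassi and Robere [18, 19] proved bounds of $2^{\Omega(N)}$ by lifting Nullstellensatz degree. Programs of degree $2$ already simulate monotone circuits. For these, the approximation method [22] gives bounds of $2^{N^{1/2-o(1)}}$ [6] (see also [5]), and resolution width can be lifted to circuit size [11]. Recent work has given strong bounds for further static measures, such as rectangle covers [17] and semidefinite relaxations [15].

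Monotone circuits and span programs are incomparable [12, 18], so neither line of work applies to the general model. A span program performs one round of linear algebra. A circuit runs for many rounds but passes only bits between them. A polynomial program runs for many rounds and passes entire subspaces.

### 1.1 Our Results

Our main result is a lower bound that is optimal up to the constant in the exponent.

**Theorem 1.1 (Main result).** *There are a constant $c>0$ and a polynomial-time computable family of monotone functions $f_N\colon\{0,1\}^N\to\{0,1\}$, for infinitely many $N$, with the following property. Over every field, every monotone polynomial program for $f_N$ has size at least $2^{cN}$.*

In particular, a program of degree $D$ needs $2^{\Omega(N/D)}$ variables.

We derive Theorem 1.1 from a lifting theorem, using a standard construction of monotone functions [21, 13, 12]. Let $\mathcal S$ be a system of constraints on $z\in\{0,1\}^n$. We identify each constraint $C$ with the $0/1$ indicator of its violation, and write $\operatorname{var}(C)$ for the set of variables it involves.

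Fix an integer $m$, and replace each $z_i$ by $m$ copies $y_{i,1},\dots,y_{i,m}$. For $\sigma\in[m]^{\operatorname{var}(C)}$, let $C_\sigma(y)$ be the result of substituting $y_{i,\sigma_i}$ for each $z_i$ in $C$. We use one input bit for each pair $(C,\sigma)$, and consider two kinds of inputs:

- For $x\in[m]^n$, the input $w^+(x)$ selects the pairs with $\sigma=x|_{\operatorname{var}(C)}$.
- For an assignment $y$, the input $w^-(y)$ selects the pairs with $C_\sigma(y)=0$.

Thus $w^+(x)$ is a copy of $\mathcal S$, whereas $w^-(y)$ is satisfiable.

**Theorem 1.2 (Lifting).** *For every $\epsilon\in(0,1]$ there is an integer $m$ with the following property. Let $\mathcal S$ be a system of constraints of arity at most $k$ in $n\ge\max\{2k,10\}/\epsilon$ variables. Suppose that $\mathcal S$ has no polynomial calculus refutation of degree $\lceil\epsilon n\rceil$ over $\mathbb F$. Then every monotone polynomial program over $\mathbb F$ that accepts all $w^+(x)$ and rejects all $w^-(y)$ has size greater than $2^n$.*

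The bound also covers any combination of the two special cases above.

**Corollary 1.3.** *Over every field, monotone circuits whose gates are arbitrary monotone span programs need total size $2^{\Omega(N)}$ to compute $f_N$.*

**Remark.** Our value of $m$ is doubly exponential in $1/\epsilon$, so the constant $c$ is very small. We do not obtain a lifting theorem with small gadgets for systems of sublinear degree.

In Section 6, we apply the same argument to dag-like protocols and to algebraic proofs.

### 1.2 Our Techniques

In outline, our argument resembles the one that Sherstov [25, §§3–4] used for communication problems of the form $f(x\wedge y)$ and $f(x\vee y)$. The rows of his matrices come from unrelated functions, so the pattern matrix method [24] does not apply directly. He first isolates a structured part of the matrix by a combinatorial argument. He then shows that a single dual object serves all of its rows, so that only the pattern matrix of that object needs to be analyzed.

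In our setting, a program gives rise to a space $\mathcal U$ of arbitrary functions of $y$, and to a second space of multipliers. Accepting $w^+(x)$ amounts to deriving the constant $1$ inside $\mathcal U$ from the constraints that $x$ selects. The derivation depends on $x$ and can have exponentially many rounds. We therefore need an invariant that loses nothing from one round to the next.

The *combinatorial* step finds a small set $T$ of coordinates and a few linear operators that turn every function in $\mathcal U$ into a low-degree polynomial in $y|_T$. The function can be recovered from these polynomials, and the operators do not depend on $x$. This is the main new ingredient. Its proof combines the removal of a few bad inputs, as in [11], with Shearer's lemma [7] and a dimension count in the style of Frankl and Wilson [10].

The *algebraic* step finds an $x$ for which multiplication by a fixed small space of functions never turns derivable polynomials into an underivable one of low degree. If there were no such $x$, each $x$ would have its own counterexample. One dual polynomial detects half of these counterexamples, and we bound the rank of the resulting matrix from both sides. We measure rank by counting monomials, as in [2] and [25, §6]. This step builds on Razborov's rank method [23] and on the algebraic gaps of Pitassi and Robere [19]; see also [9].

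The invariant is then that all operators map the current function to derivable polynomials.

## 2 Preliminaries

Throughout, $\mathbb F$ is an arbitrary field and logarithms are binary. For spaces $\mathcal A,\mathcal B$ of $\mathbb F$-valued functions, $\mathcal A\cdot\mathcal B$ denotes the span of the pointwise products. Its dimension is at most $\dim\mathcal A\cdot\dim\mathcal B$.

### 2.1 Multilinear Polynomials

For a finite set $V$, we identify functions $\{0,1\}^V\to\mathbb F$ with multilinear polynomials. Let $P_j(V)$ be the space of those of degree at most $j$, with $P_{-1}(V)=0$. For every real $\kappa\ge1$,

$$\dim P_j(V)\le\sum_{i\le j}\frac{|V|^i}{i!}\le\kappa^j e^{|V|/\kappa}.\tag{2.1}$$

We use the nondegenerate bilinear form

$$\langle p,q\rangle=\sum_{\zeta\in\{0,1\}^V}(-1)^{|V|-|\zeta|}\,p(\zeta)q(\zeta).$$

It equals the coefficient of $\prod_{v\in V}\zeta_v$ in $pq$, so it vanishes when $\deg p+\deg q<|V|$. Comparing dimensions gives

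$$P_j(V)^\perp=P_{|V|-j-1}(V).\tag{2.2}$$

### 2.2 Polynomial Calculus

Let $\mathcal S$ be a system of arity at most $\Delta$ in the variables $z_1,\dots,z_n$. Let $I=I_\Delta(\mathcal S)$ be the smallest subspace of $P_\Delta([n])$ that contains the constraints, and contains $z_iq$ whenever it contains a polynomial $q$ of degree less than $\Delta$. If $\mathcal S$ has no refutation of degree $\Delta$, then $1\notin I$. Multiplying by one variable at a time shows that

$$q\in I,\ \ \deg q\le j\le\Delta\quad\Longrightarrow\quad q\cdot P_{\Delta-j}([n])\subseteq I.\tag{2.3}$$

The *flow system* of a directed graph has a Boolean variable $z_e$ for each edge, and the following constraint for each vertex $v$:

$$\sum_{e\text{ enters }v}(1-2z_e)-\sum_{e\text{ leaves }v}(1-2z_e)\ \ge\ 1.\tag{2.4}$$

**Theorem 2.1 (Alekhnovich and Razborov [1]).** *For every sufficiently large constant $k$ there is $\epsilon>0$ with the following property. Let $G$ be an orientation of a $k$-regular Ramanujan graph with $n$ edges, where $n$ is sufficiently large. Then over every field, the flow system of $G$ has no polynomial calculus refutation of degree $\lceil\epsilon n\rceil$.*

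### 2.3 Pattern Matrices and Windows

Put $\Omega=[n]\times[m]$, and call the sets $\{i\}\times[m]$ *blocks*. For $y\in\{0,1\}^\Omega$ and $x\in[m]^n$, write $y|_x=(y_{1,x_1},\dots,y_{n,x_n})$. The *pattern matrix* of a function $\psi$ on $\{0,1\}^n$ is $[\psi(y|_x)]_{x,y}$. This is the matrix of [24] without its masking bits.

A *$b$-window* is a set $T\subseteq\Omega$ with exactly $b$ elements in each block. We say that $x$ *lies in* $T$ if $(i,x_i)\in T$ for all $i$. A *fiber* of $T$ is a set of the form $\{y:y|_T=\zeta\}$. We regard functions of $y|_T$ also as functions of $y$.

### 2.4 Projections

For $S\subseteq\{0,1\}^V$ and $W\subseteq V$, write $S|_W=\{y|_W:y\in S\}$.

**Lemma 2.2.** *Let $S\subseteq\{0,1\}^V$ have density $\delta>0$. Let $W\subseteq V$ be a random set that contains each element with probability $\rho$, and let $\alpha\in\{0,1\}^W$ be uniform. Then $\Pr[\alpha\in S|_W]\ge\delta^\rho$.*

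*Proof.* Shearer's lemma [7], applied to the uniform distribution on $S$, gives $\mathbf E\log\bigl|S|_W\bigr|\ge\rho\log|S|$. Also, $\mathbf E|W|=\rho|V|$. By convexity,

$$\Pr[\alpha\in S|_W]=\mathbf E\,2^{\log|S|_W|-|W|}\ge2^{\rho(\log|S|-|V|)}=\delta^\rho.\qquad\square$$

### 2.5 Circuits with Span Program Gates

A *monotone span program gate* has inputs $h_1,\dots,h_j$, repetitions allowed, and linear forms $v_1,\dots,v_j$ and $\tau\neq0$ in its own variables. It outputs $1$ if and only if $\tau$ is spanned by the forms $v_i$ with $h_i=1$. Its size is $j$ plus the number of its variables. AND and OR gates are special cases. The next proposition combines the simulations mentioned in the introduction.

**Proposition 2.3.** *A circuit of monotone span program gates, with $N$ inputs and total size $S$, can be simulated by a monotone polynomial program of degree $2$ with $O(S+N)$ variables.*

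*Proof.* Introduce a variable $\xi_g$ for each gate and each input bit, and a variable $\eta_{g,i}$ for each wire. Let $A_e$ be spanned by $\xi_e$. Let $A_0$ be spanned by $1-\xi_{\rm out}$ and, for each gate $g$, by the polynomials $\xi_g-\tau$ and $v_i-\xi_{h_i}\eta_{g,i}$.

By induction, $\xi_g\in\mathcal I(w)$ for every gate that evaluates to $1$. So the program accepts when the circuit does.

Suppose that the circuit rejects. Set $\xi_g$ to $1$ minus the value of $g$. In a gate with value $1$, set its own variables to $0$. In a gate with value $0$, set them so that $\tau=1$ and $v_i=0$ whenever $h_i=1$. Finally, set $\eta_{g,i}$ to the value of $v_i$. All selected polynomials vanish at this point, so $1\notin\mathcal I(w)$. $\square$

## 3 Combinatorial Ingredients

In this section, we show that any small space of functions can be described by low-degree polynomials on a suitable window. Fix positive integers $n,b,d,L$, and put

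$$t=bn,\qquad\kappa=2^{6L},\qquad m=L\kappa b.$$

We assume that

$$2t/L\le d<t.\tag{3.1}$$

Let $\mathcal U$ be any space of functions $\{0,1\}^\Omega\to\mathbb F$ with $\dim\mathcal U\le2^t$.

**Lemma 3.1.** *There are a $b$-window $T$ and a set $Y\subseteq\{0,1\}^\Omega$ that meets every fiber of $T$, with the following property. Among the restrictions to $Y$ of the functions in $P_{t-d-1}(T)\cdot\mathcal U$, no nonzero one is supported on a single fiber of $T$.*

*Proof.* We first construct $Y$. Put $\mathcal V=P_t(\Omega)\cdot\mathcal U$. Since $|\Omega|=L\kappa t$, inequality (2.1) gives

$$\dim\mathcal V\le K:=(2eL\kappa)^t.$$

Start with $Y=\{0,1\}^\Omega$. As long as some function in $\mathcal V$ has a nonempty support in $Y$ of size less than $2^{|\Omega|-t}/K$, delete that support from $Y$. Each deletion lowers the dimension of $\mathcal V$ restricted to $Y$. Hence there are at most $K$ deletions, and fewer than $2^{|\Omega|-t}$ points are deleted in all. It follows that $Y$ meets every fiber of every $b$-window.

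From now on, all functions are restricted to $Y$. Every nonzero function in $\mathcal V$ has support of size at least $2^{|\Omega|-t}/K$.

Suppose that every $b$-window $T$ fails. Then for each $T$ there is a nonzero function $e_T\in P_{t-d-1}(T)\cdot\mathcal U$ whose support $S_T$ lies in a fiber $\{y:y|_T=\zeta_T\}$. Since $e_T\in\mathcal V$, the set $S_T$ has density at least $1/K$ in this fiber.

Choose a uniformly random $\kappa b$-window $Z$ and a uniformly random $\alpha\in\{0,1\}^Z$. Call a $b$-window $T\subseteq Z$ *active* if

1. $\alpha$ differs from $\zeta_T$ in every coordinate of $T$, and
2. some point $y^T\in S_T$ agrees with $\alpha$ on $Z\setminus T$.

We bound the number of active windows from both sides.

*Upper bound.* Let $T$ and $T'$ be active, and suppose that $e_{T'}(y^T)\ne0$. Then $y^T$ agrees with $\zeta_{T'}$ on $T'$, so it differs from $\alpha$ throughout $T'$. But $y^T$ agrees with $\alpha$ on $Z\setminus T$. Hence $T'\subseteq T$, which forces $T'=T$.

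As $e_T(y^T)\ne0$, the functions $e_T$ for active $T$ are linearly independent. They all lie in $P_{t-d}(Z)\cdot\mathcal U$, and $|Z|=\kappa t$. By (2.1), there are at most $2^t\kappa^{t-d}e^t$ active windows.

*Lower bound.* Fix $T$ and condition on $T\subseteq Z$. Condition 1 holds with probability $2^{-t}$, independently of condition 2. Each element of $\Omega\setminus T$ lies in $Z$ with probability $(\kappa b-b)/(m-b)\le1/L$. By Lemma 2.2, condition 2 holds with probability at least $K^{-1/L}$.

Every $Z$ contains $\binom{\kappa b}{b}^n\ge\kappa^t$ windows $T$. So the expected number of active windows is at least $\kappa^t2^{-t}K^{-1/L}$.

Comparing the two bounds, and using $2eL\le(2e)^L$, we obtain

$$\kappa^d\le(4e)^tK^{1/L}\le(8e^2)^t\kappa^{t/L}<2^{6t}\kappa^{t/L}=\kappa^{2t/L}.$$

This contradicts (3.1). $\square$

We will use Lemma 3.1 in dual form. Given $T$ and $Y$, a *fiber operator* is a map $\lambda$ from functions on $Y$ to functions on $\{0,1\}^T$ of the form

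$$(\lambda h)(\zeta)=(-1)^{t-|\zeta|}\sum_{y\in Y:\ y|_T=\zeta}c(y)h(y),\tag{3.2}$$

where $c\colon Y\to\mathbb F$. Such an operator is linear, and it satisfies

$$\lambda(hq)=q\cdot\lambda h\qquad\text{for every function $q$ of $y|_T$.}\tag{3.3}$$

**Theorem 3.2.** *There are a $b$-window $T$, a set $Y$ meeting every fiber of $T$, fiber operators $\lambda_1,\dots,\lambda_r$, and functions $g_1,\dots,g_r\colon Y\to\mathbb F$, where $r\le b^de^n\dim\mathcal U$, such that every $u\in\mathcal U$ satisfies*

$$\lambda_au\in P_d(T),\qquad a=1,\dots,r,\tag{3.4}$$

$$u(y)=\sum_{a=1}^rg_a(y)\,(\lambda_au)(y|_T),\qquad y\in Y.\tag{3.5}$$

*Proof.* Take $T$ and $Y$ from Lemma 3.1, and let $\mathcal K\subseteq\mathbb F^Y$ be the restriction of $P_{t-d-1}(T)\cdot\mathcal U$. Let $\Lambda$ be the space of operators (3.2) whose weight function $c$ is orthogonal to $\mathcal K$ under the standard dot product.

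For $\lambda\in\Lambda$, $u\in\mathcal U$ and $q\in P_{t-d-1}(T)$, we have

$$\langle\lambda u,q\rangle=\sum_{y\in Y}c(y)u(y)q(y|_T)=0.$$

By (2.2), $\lambda u\in P_d(T)$. Choose $\lambda_1,\dots,\lambda_r\in\Lambda$ whose restrictions to $\mathcal U$ form a basis for all such restrictions. Then (3.4) holds. Also $r\le\dim\mathcal U\cdot\dim P_d(T)$, which gives the stated bound by (2.1).

Now fix $y\in Y$ and put $\zeta=y|_T$. Suppose that $u\in\mathcal U$ has $(\lambda_au)(\zeta)=0$ for all $a$. Then $(\lambda u)(\zeta)=0$ for all $\lambda\in\Lambda$. In other words, the product of $u$ with the indicator of the fiber $\zeta$ is orthogonal to $\mathcal K^\perp$, and so belongs to $\mathcal K$. By Lemma 3.1, this product vanishes on $Y$. In particular, $u(y)=0$.

The functional $u\mapsto u(y)$ thus vanishes on the common kernel of the functionals $u\mapsto(\lambda_au)(\zeta)$. It is therefore a linear combination of them, and we let $g_a(y)$ be the coefficients. $\square$

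## 4 Algebraic Ingredients

Fix integers $1\le d\le\Delta\le n$ and a system $\mathcal S$ of arity at most $\Delta$, and put $I=I_\Delta(\mathcal S)$. We begin with a dual polynomial that serves many underivable polynomials at once.

**Lemma 4.1.** *Let $q_1,\dots,q_s$ be polynomials in $z_1,\dots,z_n$ that do not belong to $I$. Then there is $\psi\colon\{0,1\}^n\to\mathbb F$ such that:*

1. *$\deg(\psi q)<n-\Delta+d$ for every $q\in I$ of degree at most $d$;*
2. *$\deg(\psi q_i)=n$ for at least half of the indices $i$.*

*Proof.* Let $\psi$ be the sum of a uniformly random subset of a basis of $I^\perp$.

If $q\in I$ has degree at most $d$ and $q'\in P_{\Delta-d}([n])$, then $qq'\in I$ by (2.3). Hence $\langle\psi q,q'\rangle=\langle\psi,qq'\rangle=0$. Item 1 follows from (2.2).

Since $q_i\notin I$, some basis element is not orthogonal to $q_i$. So $\langle\psi,q_i\rangle\ne0$ with probability at least $1/2$. This quantity is the top coefficient of $\psi q_i$, and item 2 follows by averaging. $\square$

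Let $T$ be a $b$-window, and let $x$ lie in $T$. Call the $n$ variables indexed by the pairs $(i,x_i)$ *selected*. Every $p\in P_d(T)$ has a unique expansion

$$p(\zeta)=\sum_\mu\mu(\zeta)\,q_\mu(\zeta|_x),\tag{4.1}$$

where $\mu$ ranges over the monomials in the unselected variables. In every nonzero term, both $\mu$ and $q_\mu$ have degree at most $d$. Define

$$J_x=\{p\in P_d(T):\ q_\mu\in I\text{ for all }\mu\}.$$

**Theorem 4.2.** *Let $\mathcal C$ be any space of functions $\{0,1\}^T\to\mathbb F$ with $\dim\mathcal C<2^{-5n}b^{\Delta-3d}$. Then some $x$ lying in $T$ satisfies*

$$(\mathcal C\cdot J_x)\cap P_d(T)\subseteq J_x.\tag{4.2}$$

*Proof.* Suppose not. For each of the $b^n$ choices of $x$, pick $p_x\in(\mathcal C\cdot J_x)\cap P_d(T)$ outside $J_x$. Then $p_x$ has a coefficient $q_x\notin I$ in the expansion (4.1). Apply Lemma 4.1 to the polynomials $q_x$. We obtain $\psi$ and a set $X$ of at least $b^n/2$ choices of $x$ with $\deg(\psi q_x)=n$.

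Consider the matrix

$$M=\bigl[\psi(\zeta|_x)\,p_x(\zeta)\bigr]_{x\in X,\ \zeta\in\{0,1\}^T}.$$

It is the entrywise product of the pattern matrix of $\psi$ with the matrix whose rows are the $p_x$.

*Upper bound on the rank.* If $p\in J_x$, then by (4.1) and item 1 of Lemma 4.1, the polynomial $\psi(\zeta|_x)p(\zeta)$ has degree less than $n-\Delta+2d$. Every row of $M$ therefore lies in $\mathcal C\cdot P_{n-\Delta+2d}(T)$. By (2.1),

$$\operatorname{rk}M\le e^n\,b^{n-\Delta+2d}\dim\mathcal C.$$

*Lower bound on the rank.* Order the multilinear monomials by degree, breaking ties in a fixed way. View row $x$ of $M$ as a polynomial. It has degree at least $n$, because $\deg(\psi q_x)=n$. Each of its monomials has at most $d$ unselected variables. So its leading monomial has at most $n+d\le2n$ variables, of which at least $n-d$ are selected.

A given monomial can lead at most $4^nb^d$ rows. Indeed, there are at most $4^n$ ways to specify which of its variables are selected, and this determines $x$ in all but at most $d$ blocks. Polynomials with distinct leading monomials are linearly independent, so

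$$\operatorname{rk}M\ge\frac{b^n}{2\cdot4^nb^d}.$$

The two bounds give $\dim\mathcal C\ge b^{\Delta-3d}/(2(4e)^n)\ge2^{-5n}b^{\Delta-3d}$, a contradiction. $\square$

## 5 Lower Bounds for Polynomial Programs

Given $\epsilon\in(0,1]$, put $b=2^{\lceil40/\epsilon\rceil}$. Let $L$ be the least power of $2$ with $L\ge40b/\epsilon$, and put $m=L2^{6L}b$. We first combine the two previous sections into a statement about spaces of functions.

**Theorem 5.1.** *Let $\mathcal S$ satisfy the hypotheses of Theorem 1.2. Let $\mathcal U$ and $\mathcal B$ be spaces of functions $\{0,1\}^\Omega\to\mathbb F$, each of dimension at most $2^{3n}$, with $1\in\mathcal U$. Then there are $x\in[m]^n$ and a subspace $\mathcal D\subseteq\mathcal U$ such that:*

1. *if $C\in\mathcal S$ and $u\in\mathcal U$ vanishes wherever $C(y|_x)=0$, then $u\in\mathcal D$;*
2. *$(\mathcal B\cdot\mathcal D)\cap\mathcal U\subseteq\mathcal D$;*
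3. *$1\notin\mathcal D$.*

*Proof.* Put $\Delta=\lceil\epsilon n\rceil$, $d=\lfloor\Delta/10\rfloor$ and $t=bn$. Since $\Delta\ge10$, we have $d\ge\epsilon n/20\ge2t/L$. Also $d<t$ and $\dim\mathcal U\le2^t$.

Theorem 3.2 therefore provides $T$, $Y$, operators $\lambda_a$ and functions $g_a$, with $r\le2^{5n}b^d$. For each $\zeta\in\{0,1\}^T$, fix a point $y^\zeta\in Y$ in the fiber $\zeta$. Let $\mathcal C$ be the span of the functions

$$\lambda_a(\beta g_{a'})\quad(\beta\in\mathcal B;\ a,a'\le r)\qquad\text{and}\qquad\zeta\mapsto g_a(y^\zeta)\quad(a\le r).$$

Since $b^{\Delta-5d}\ge b^{\Delta/2}\ge2^{20n}$, we have

$$\dim\mathcal C\le r^22^{3n}+r\le2^{14n}b^{2d}<2^{-5n}b^{\Delta-3d}.$$

Let $x$ be given by Theorem 4.2, and define

$$\mathcal D=\{u\in\mathcal U:\ \lambda_au\in J_x\text{ for all }a\}.$$

*Item 1.* Here $u=u\cdot C(y|_x)$. As $x$ lies in $T$, equation (3.3) gives $\lambda_au=C(\zeta|_x)\cdot\lambda_au$. So each coefficient $q_\mu$ of $\lambda_au$ in (4.1) satisfies $q_\mu=Cq_\mu$. Now $C\in I$ has degree at most $k$, and $\deg q_\mu\le d\le\Delta-k$. By (2.3), $q_\mu\in I$.

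*Item 2.* Let $v=\sum_i\beta_iu_i$ belong to $\mathcal U$, where $\beta_i\in\mathcal B$ and $u_i\in\mathcal D$. Expand each $u_i$ by (3.5) and apply (3.3). This gives

$$\lambda_av=\sum_i\sum_{a'}\lambda_a(\beta_ig_{a'})\cdot\lambda_{a'}u_i\ \in\ \mathcal C\cdot J_x.$$

Since $v\in\mathcal U$, we also have $\lambda_av\in P_d(T)$ by (3.4). Hence $\lambda_av\in J_x$ by (4.2).

*Item 3.* Evaluating (3.5) for $u=1$ at the points $y^\zeta$ gives

$$1=\sum_ag_a(y^\zeta)\,(\lambda_a1)(\zeta)\qquad\text{for all }\zeta\in\{0,1\}^T.$$

If $1\in\mathcal D$, the right-hand side lies in $\mathcal C\cdot J_x$. Then $1\in J_x$ by (4.2), and so $1\in I$. This contradicts the hypothesis on $\mathcal S$. $\square$

We can now prove the results stated in the introduction.

*Proof of Theorem 1.2.* Consider a program of size $s\le2^n$ that rejects every $w^-(y)$. We show that it also rejects some $w^+(x)$.

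For each $y$, the subspace $\mathcal I_y=\mathcal I(w^-(y))$ is closed and does not contain $1$. Choose a linear map $\pi_y\colon E\to\mathbb F^s$ with kernel $\mathcal I_y$, such that the first coordinate of $\pi_y(1)$ is $1$. For $p\in E$ and $h\in[s]$, let $\phi_h(p)$ be the function $y\mapsto\pi_y(p)_h$. Let $\mathcal U$ be the span of these functions. Then $\dim\mathcal U\le s^2$, and $1=\phi_1(1)\in\mathcal U$.

Put $E_j=\{p\in E:\xi_jp\in E\}$. Since $\mathcal I_y$ is closed, $\pi_y(p)=0$ implies $\pi_y(\xi_jp)=0$ for $p\in E_j$. Hence there is an $s\times s$ matrix $B_j(y)$ with

$$\pi_y(\xi_jp)=B_j(y)\,\pi_y(p),\qquad p\in E_j.\tag{5.1}$$

Let $\mathcal B$ be the span of the entries of $B_1,\dots,B_\nu$, viewed as functions of $y$. Then $\dim\mathcal B\le s^3$.

Take $x$ and $\mathcal D$ from Theorem 5.1, and put

$$\mathcal I^*=\{p\in E:\ \phi_h(p)\in\mathcal D\text{ for all }h\}.$$

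This subspace has the following properties.

- It contains $A_0$, because $\pi_y$ vanishes on $A_0$ for every $y$.
- It contains $A_{(C,\sigma)}$ for every pair selected by $w^+(x)$. Indeed, if $C(y|_x)=0$, then $w^-(y)$ selects the same pair, so $\pi_y$ vanishes on $A_{(C,\sigma)}$. Item 1 now applies.
- It is closed, by (5.1) and item 2.
- It does not contain $1$, by item 3.

Therefore $1\notin\mathcal I(w^+(x))$, and the program rejects $w^+(x)$. $\square$

*Proof of Theorem 1.1.* Fix $k$ large enough for Theorem 2.1, and such that $k$-regular Ramanujan graphs can be constructed in polynomial time [16]. Orient such a graph arbitrarily, let $n$ be its number of edges, and let $\mathcal S$ be its flow system. Take $\epsilon$ from Theorem 2.1 and $m$ from Theorem 1.2. The number of pairs $(C,\sigma)$ is $N=(2n/k)m^k=O(n)$.

Each pair stands for an inequality (2.4) in the variables $y_{i,j}$. Define $f_N(w)=1$ if and only if the inequalities selected by $w$ have no *real* solution. This function is monotone, and it is computable in polynomial time by linear programming.

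The inequalities selected by $w^+(x)$ sum to $0\ge2n/k$, so $f_N(w^+(x))=1$. Those selected by $w^-(y)$ are satisfied by $y$, so $f_N(w^-(y))=0$. By Theorems 2.1 and 1.2, every program for $f_N$ has size greater than $2^n$. None of the constants depends on the field. $\square$

Corollary 1.3 follows from Theorem 1.1 and Proposition 2.3.

**Remark.** Any constant-arity system with $O(n)$ constraints and a linear degree bound can replace the flow system. In characteristic other than $2$, one can use Tseitin's parity equations [4]. The hard function is then unsatisfiability of a system of linear equations over $\mathbb F_2$.

## 6 Results for Dag-Like Protocols and Proofs

Theorem 5.1 makes no reference to polynomial programs, and it applies directly to two other models. Throughout this section, $\mathcal S$ and $m$ are as in that theorem.

Consider the communication problem in which Alice holds $x\in[m]^n$, Bob holds $y\in\{0,1\}^\Omega$, and they must find a constraint with $C(y|_x)=1$. A *dag-like protocol over $\mathbb F_q$* is a sequence of matrices over $\mathbb F_q$, indexed by $x$ and $y$, whose last member has no zero entry. Each matrix must satisfy one of two conditions:

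- its support is contained in $\{(x,y):C(y|_x)=1\}$ for a single $C\in\mathcal S$; or
- its support is contained in the union of the supports of two earlier matrices.

The *cost* of the protocol is the sum of the ranks. Matrices of rank one give the usual dag-like protocols with rectangles [26, 11]. Larger ranks allow nodes that have no small cover by rectangles, such as the support of the inner product function.

**Theorem 6.1.** *If the degree hypothesis on $\mathcal S$ holds over $\mathbb F_q$, then every dag-like protocol over $\mathbb F_q$ has cost greater than $2^{n/q}-1$.*

*Proof.* Suppose that the cost is at most $2^{n/q}-1$. Let $\mathcal U$ be spanned by $1$ and the rows of all the matrices. Let $\mathcal B$ be spanned by all products of $2q-2$ elements of $\mathcal U$. Both spaces have dimension at most $2^{2n}$. Take $x$ and $\mathcal D$ from Theorem 5.1.

We claim that row $x$ of every matrix lies in $\mathcal D$. For a matrix of the first kind, this is item 1. For one of the second kind, let $u$ be its row, and let $u',u''$ be the rows of the two earlier matrices. Then

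$$u=u\,(u')^{q-1}+u\,\bigl(1-(u')^{q-1}\bigr)(u'')^{q-1}\ \in\ \mathcal B\cdot\operatorname{span}\{u',u''\},$$

and the claim follows by induction from item 2.

Row $x$ of the last matrix is a function $u$ without zeros. So $1=u^{q-2}\cdot u\in\mathcal D$, contradicting item 3. $\square$

We close with a consequence for proofs. Since $m$ is a power of $2$, we can write $x$ in binary. Let $\mathcal S^m$ be the system, in the bits of $x$ and $y$, that consists of the polynomials

$$\mathbf 1\bigl[x|_{\operatorname{var}(C)}=\sigma\bigr]\cdot C_\sigma(y).$$

It has $O(n)$ variables and constant arity when $k$ and $\epsilon$ are constants. Each line of a polynomial calculus refutation of $\mathcal S^m$ defines a matrix indexed by $x$ and $y$.

**Theorem 6.2.** *Let $n$ be large enough that $nm<2^{3n}$. In every polynomial calculus refutation of $\mathcal S^m$ over $\mathbb F$, of any degree, the ranks of the lines sum to at least $2^{3n}$.*

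*Proof.* Suppose not. Let $\mathcal U$ be spanned by $1$ and the rows of all the lines, and put $\mathcal B=P_1(\Omega)$. Take $x$ and $\mathcal D$ from Theorem 5.1.

Row $x$ of an axiom lies in $\mathcal D$ by item 1. Linear combinations preserve membership in $\mathcal D$. So does multiplication by a bit of $x$, which is a scalar on this row. Multiplication by a bit of $y$ preserves membership by item 2. Hence the final line gives $1\in\mathcal D$, contradicting item 3. $\square$

The rank of a line is at most its number of monomials, and it can be exponentially smaller. For example, it is at most the width of a read-once oblivious algebraic branching program that computes the line and reads $x$ before $y$. Theorem 6.2 thus holds even when lines are written in this succinct form, in the spirit of Tzameret's calculus over ordered formulas [27].
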